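# The Baik–Deift–Johansson theorem in conjugacy classes of the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma$ be uniform in a conjugacy class of $S_n$ with $a_1$ fixed points and $a_2$ two-cycles. We prove that, for every class, the joint law of the first $k$ rows and columns of the Robinson–Schensted shape of $\sigma$ depends only on $n,a_1,a_2$, up to a polylogarithmic error. We then prove that the longest increasing subsequence has GUE Tracy–Widom fluctuations whenever $a_1\le n^{1/2-\varepsilon}$ and $2a_2\le(1-\varepsilon)n$. Both conditions are optimal up to $\varepsilon$. We also prove a conjecture of Dubach.

## 1. Introduction

Throughout, $\sigma$ is uniform in the conjugacy class of $S_n$ with $a_i$ cycles of length $i$, and $n'=n-a_1$. Its Robinson–Schensted shape has rows $\lambda_i$ and columns $\lambda_i'$. Thus $\lambda_1=\mathrm{LIS}(\sigma)$ and $\lambda_1'=\mathrm{LDS}(\sigma)$ are the lengths of the longest increasing and decreasing subsequences.

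Campion Loth, Levet, Liu, Stucky, Sundaram and Yin [CL] showed that the mean of a weighted inversion statistic depends only on $n,a_1,a_2$, and asked for limit laws on conjugacy classes. Such laws are now known for pattern counts [HR, FK, Du]. Those statistics are sums of terms that each involve boundedly many values of $\sigma$, and the methods do not reach $\mathrm{LIS}$.

### Previous results

- For a uniform permutation, $(\mathrm{LIS}-2\sqrt n)/n^{1/6}$ converges to the GUE Tracy–Widom law $F_2$ [BDJ]. The first $k$ rows converge jointly to the top $k$ points of the Airy point process [BOO, Jo, Ok].
- Baik and Rains [BR] solved the case of involutions. Without fixed points, the limits for $\mathrm{LIS}$ and $\mathrm{LDS}$ are of GSE and GOE type.
- Kammoun [Ka] proved the Tracy–Widom and Airy limits when
$$\min_i\Big(\sum_{j\le i}a_j+\frac{\sqrt n}{i}\sum_{j>i}a_j\Big)=o(n^{1/6}).$$
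This forces $a_j=o(n^{1/6})$ for every fixed $j$.
- For general classes, Dubach [Du] proved the limit shape and $\mathrm{LDS}\sim2\sqrt{n'}$. When $a_1=o(\sqrt n)$ he showed that $\mathrm{LIS}/\sqrt n$ lies asymptotically in $[2,2\sqrt3]$, and conjectured that it tends to $2$.

For a random product of $n/3$ disjoint 3-cycles, these results do not determine even the first order of $\mathrm{LIS}$.

### New results

Put $E_k(\sigma)=(\lambda_1,\dots,\lambda_k,\lambda_1',\dots,\lambda_k')$.

**Theorem 1.** For every $k$ there is $C$ with the following property. If $\sigma,\tau$ are uniform in any two conjugacy classes of $S_n$ with the same $a_1$ and $a_2$, they can be coupled so that
$$\mathbb E\|E_k(\sigma)-E_k(\tau)\|\le C\log^C(n'+2).$$

**Theorem 2.** Fix $\varepsilon>0$ and consider any sequence of classes with $n'\to\infty$.

(a) If $a_1\le n^{1/2-\varepsilon}$ and $2a_2\le(1-\varepsilon)n$, then $(\mathrm{LIS}(\sigma)-2\sqrt n)/n^{1/6}\Rightarrow F_2$.

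(b) If $2a_2\le(1-\varepsilon)n'$, then $(\mathrm{LDS}(\sigma)-2\sqrt{n'})/n'^{1/6}\Rightarrow F_2$.

The exponent $1/2$ cannot be increased, since $\mathrm{LIS}\ge a_1$. Both conclusions fail when $2a_2=n$, by [BR].

**Theorem 3.** Consider any sequence of classes with $n'\to\infty$.

(a) $\mathrm{LIS}(\sigma)=2\sqrt n+O_{\mathbb P}(n^{1/6}+a_1)$ and $\mathrm{LDS}(\sigma)=2\sqrt{n'}+O_{\mathbb P}(n'^{1/6})$. In particular, Dubach's conjecture holds.

(b) If $a_2\le n'^{2/3-\varepsilon}$, then $((\lambda_i'-2\sqrt{n'})/n'^{1/6})_{i\le k}$ converges to the top $k$ Airy points. If also $a_1=o(n^{1/6})$, the same holds for the rows.

By conditioning, these results extend to conjugation-invariant permutations with random cycle type. We do not identify the limit laws in the boundary regimes $a_1=n^{1/2-o(1)}$ and $2a_2=n'-o(n')$. We also do not prove the joint Airy limit in the whole range of Theorem 2.

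Sections 2–3 prove Theorem 1 by a Lindeberg replacement argument, starting from the point process of [Du]. What remains is a Poisson process with extra points on the diagonal and a partial reflection symmetry. Sections 4–8 analyse it, using the directed landscape for Theorem 2.

## 2. Diagrams and tame chains

A *diagram* is a finite disjoint union of directed paths and directed cycles, with loops allowed and no isolated vertices. We identify it with its edge set. Give its vertices independent uniform labels $U_v\in[0,N]$, and identify the edge $(u,v)$ with the point $(U_u,U_v)$. "The diagonal" is the line $x=y$.

For a set $S$ of edges, let $G_j^+(S)$ be the largest size of a union of $j$ increasing chains in $S$. Define $G_j^-(S)$ likewise for decreasing chains, and put $G=(G_j^\pm)_{j\le k}$. By Greene's theorem [Gr], these are the partial sums of the rows and columns of the shape of the permutation formed by the points. If the diagram is the cycle graph of a permutation, the points form a uniform element of its conjugacy class [Du].

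In Sections 2–3, $N$ is large and $H$ is a diagram with $N^2$ non-loop edges and any number of loops. Constants depend only on $k$. Set
$$\Lambda=\log N,\qquad D=\Lambda^{100},\qquad M=\lceil ND^2\rceil .$$
We write $A\lesssim B$ for $A\le C\Lambda^CB$. An event holds *w.o.p.* if it fails with probability $O_A(N^{-A})$ for every $A$.

A sum of indicators with mean $\mu$ and a dependency graph of bounded degree equals $\mu+O(\Lambda\sqrt\mu+\Lambda^2)$ w.o.p. To see this, split it into boundedly many sums of independent terms and apply Chernoff's bound. We use this fact freely.

**Lemma 2.1.** W.o.p. the following holds for all $h\in[\Lambda^{20},N^{1/4}]$ and all axis-parallel rectangles $R\subset[0,N]^2$ with sides at most $h$.

1. A monotone chain in $R$ lying strictly on one side of the diagonal has at most $2\sqrt{|R|}+Ch^{3/4}$ points.
2. If the interior of $R$ misses the diagonal, it contains increasing and decreasing chains with at least $2\sqrt{|R|}-Ch^{3/4}$ points.

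*Proof.* Rounding to a unit grid changes the bounds by $O(\sqrt h)$. By a union bound we may therefore fix $h$, the rectangle $R=I\times J$, and a side of the diagonal. Let $R'$ be the part of $R$ on that side. W.o.p. it contains $|R'|+O(\Lambda\sqrt{|R'|}+\Lambda^2)$ points. This settles the case $|R'|\le h^{3/4}$, so assume otherwise.

Condition on the set of vertices with labels in $I\cup J$. The expected number of directed paths on three distinct such vertices is at most $N^2(2h/N)^3\le1$. So w.o.p., apart from $O(\Lambda^2)$ edges, these vertices induce only loops, isolated edges and 2-cycles. Each isolated edge or 2-cycle puts at most one point in $R'$. Given which of them do, these points are independent and uniform in $R'$.

W.o.p. the size of this sample is $|R'|(1+o(h^{-1/4}))$. It can therefore be sandwiched, w.o.p., between Poisson processes on $R'$ of intensities $1\pm h^{-1/4}$. Extend the larger one to $R$.

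For a uniform permutation of size $s$, we have $\mathbb E\,\mathrm{LIS}=2\sqrt s+O(s^{1/6})$ [BDJ]. Also $\mathbb P(|\mathrm{LIS}-m|\ge u)\le4e^{-u^2/4(m+u)}$, where $m$ is a median [Ta]. Hence a Poisson process in $R$ with mean size $\mu\le2h^2$ has longest chains of length $2\sqrt\mu+O(h^{3/4})$ w.o.p. Both claims follow. ∎

Divide $[0,N]$ into $M$ equal intervals, called *cells*. They divide the square into rows, columns and boxes. Two cells are *close* if their distance is at most $5D$. Let $W$ be the union of the boxes within distance $N^{0.99}$ of the diagonal or the antidiagonal.

A monotone chain is *tame* if:

- it lies in $W$;
- whenever two of its points share a row or column, their other coordinates lie in close cells;
- each row and each column contains at most $D^2$ of its non-loop edges.

Define $\Phi(S)$ like $G(S)$, using only tame chains. Subsets of tame chains are tame, so adding an edge increases each coordinate of $\Phi$ by $0$ or $1$.

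Let $\mathcal C(S)\subset S$ be a union of at most $k(k+1)$ tame chains that realize all coordinates of $\Phi(S)$, chosen by a fixed rule. It has $O(D^2)$ non-loop edges in each row and column, and
$$\mathcal C(S)\subset S'\subset S\quad\Longrightarrow\quad\Phi(S')=\Phi(S).\tag{2.1}$$

**Lemma 2.2.** W.o.p. $\Phi(H)=G(H)$. Moreover, $\mathbb E\|\Phi(H)-G(H)\|=O(1)$.

*Proof.* The loops form a tame chain, so always $\|\Phi(H)-G(H)\|=O(N^2)$. It suffices to prove the first claim. Work on the event of Lemma 2.1.

Take a chain from an optimal family of $j\le k$ disjoint chains. Join its points and the two appropriate corners of the square by segments, and measure length in the $\ell^1$ norm. If the chain is increasing, cut this curve into *pieces*: segments of the diagonal and excursions away from it. If it is decreasing, regard it as a single piece; it meets the diagonal once.

Consider an arc of length $\ell\ge D$ in a piece that is not a diagonal segment. Let it span a rectangle $R$ with sides $\ell(1\pm s)/2$, and call $s$ its *tilt*. We claim that the number of chain points on the arc is
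$$\ell\sqrt{1-s^2}+O(\ell^{19/20}).\tag{2.2}$$
Put $h=\ell^{1/5}$ and $L=\lceil\ell/h\rceil$. For the upper bound, cut the arc into $L$ equal parts, and also at the diagonal if necessary. Then apply Lemma 2.1(1) and Cauchy–Schwarz.

For the lower bound, divide $R$ into an $L\times L$ grid of congruent tiles. The diagonal and each of the other chains meet the interiors of at most $2L$ tiles. Consider the $\lceil\sqrt L\rceil$ lines of tiles parallel and nearest to the chord of the arc. One of them has $L-O(\sqrt L)$ tiles that avoid all these obstacles. By Lemma 2.1(2), those tiles contain a chain with at least $2\sqrt{|R|}-O(\ell/\sqrt L+Lh^{3/4})$ points. We could substitute it for the points on the arc, so optimality gives (2.2).

The function $\sqrt{1-s^2}$ has second derivative at most $-1$. So by (2.2), bisecting an arc of length $\ell\ge2D$ changes the tilt by $O(\ell^{-1/40})$. Each whole piece has tilt $0$. Bisect repeatedly until the lengths are below $2D$. Summing geometric series, every resulting arc of length $\ell$ has tilt $O(\ell^{-1/40})$, and the curve stays within $O(N^{39/40})$ of the diagonal or antidiagonal.

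The curve is thus a concatenation of arcs of length below $2D$ and tilt at most $1/2$ in absolute value. Over any arc of length $\ell$, both coordinates change by at least $(\ell-4D)/4$. This gives the second condition of tameness. The third follows because w.o.p. every axis-parallel rectangle with sides $1$ and $20D$ contains at most $D^2$ non-loop edges. ∎

## 3. Proof of Theorem 1

A set $Q$ of edges is *active over* $H_0$ if for each $e\in Q$ there is $T\subset Q\setminus\{e\}$ with
$$\Phi(H_0\cup T\cup\{e\})\ne\Phi(H_0\cup T).$$

**Proposition 3.1.** Let $H_0$ be a diagram with between $N^2/2$ and $N^2$ non-loop edges. Let $Q$ be a vertex-disjoint loopless diagram with $r\le500$ edges and $v$ vertices. The probability that $Q$ is active over $H_0$ is

- $\lesssim N^{-1}$ if $v=2$;
- $\lesssim N^{-2}$ if $v\ge3$ and $Q$ has no 2-cycle.

Split each of the $2r-v$ vertices of degree two in $Q$ into two *twins*. This gives a diagram $Q^\circ$ of $r$ disjoint edges, whose points $X_1,\dots,X_r$ are independent and uniform. Call $Q^\circ$ *aligned* if every pair of twins has labels in a common cell. We first bound the probability for $Q^\circ$, and then compare $Q$ with $Q^\circ$.

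**Lemma 3.2.** $\mathbb P(Q^\circ\text{ is aligned and active over }H_0)\lesssim N^{\lfloor v/2\rfloor-2r}$.

*Proof.* The *star* of an edge of $H_0$ consists of that edge and all edges sharing a vertex with it. Greedily choose a set $\mathcal M$ of at least $N^2/10$ non-loop edges with disjoint stars. Pick distinct $e_1,\dots,e_r\in\mathcal M$ uniformly at random. Relabel the endpoints of each $e_i$ so that its point becomes $X_i$. The new labelling $U'$ is independent of $(e_1,\dots,e_r)$.

Let $H^-$ be $H_0$ with the $r$ stars removed. Call the tuple *successful* if, in the labelling $U'$:

1. $(e_i)$ satisfies the alignment conditions;
2. $\{e_i\}$ is active over $H^-$;
3. every edge of the star of $e_i$ that lies in $W$ is $e_i$ or its reverse.

Condition on the original labels and on the $X_i$, and suppose that $Q^\circ$ is aligned and active. The sets $\mathcal C(H_0\cup T)$, for $T\subset Q^\circ$, contain $O(MD^2)=o(N^2)$ non-loop edges. With probability $1-o(1)$ the stars avoid them, and then (2.1) gives condition 2.

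An edge of the star other than $e_i$ and its reverse has one coordinate taken from $X_i$, while the other is an unchanged label. It lies in $W$ only if that label falls in one of two intervals of length $O(N^{0.99})$. W.o.p. every such interval contains only $O(N^{1.99})$ non-loop labels. In that case condition 3 also has conditional probability $1-o(1)$.

So, up to a superpolynomially small error, the probability in the lemma is at most twice the probability of success. It remains to show that for fixed $U'$ there are $\lesssim M^{\lfloor v/2\rfloor}$ successful tuples.

We recover a successful tuple one entry at a time. Suppose the $e_j$ are known for $j\in J\subsetneq\{1,\dots,r\}$. For $T\subset\{e_j:j\in J\}$, let $S_T$ be $H_0$ with the known stars removed and $T$ put back. Some $\mathcal C(S_T)$ must meet the star of an unknown $e_i$. Otherwise (2.1) would show that the unknown entries never affect $\Phi$, contradicting condition 2.

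By condition 3, the edge met is $e_i$ or its reverse, and it determines $e_i$. There are $O(1)$ choices of $T$ and $i$, and then $O(MD^2)$ choices of the edge. If edge $i$ of $Q$ is adjacent to an edge indexed by $J$, alignment puts the edge in a known row or column, leaving only $O(D^2)$ choices. The indices that are not adjacent to an earlier one form a matching in $Q$. There are at most $\lfloor v/2\rfloor$ of them, which proves the count. ∎

The *comparison graph* of a labelled diagram has the non-loop vertices as its vertices. Two are joined if their labels lie in the same cell and they have neighbours in the diagram whose labels lie in close cells. Each component lies in one cell. A component *touches* a cell $j$ if one of its vertices has a neighbour whose cell is close to $j$. All of this depends only on the cells of the labels.

**Lemma 3.3.** W.o.p., for all cells $i,j$, the components of the comparison graph of $H_0$ that lie in $i$ and touch $j$ have at most $2\Lambda^3$ vertices in total.

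*Proof.* Condition on the set $S$ of non-loop vertices in cell $i$. Call a vertex of $S$ exceptional if another vertex of $S$ is within distance two of it in $H_0$, and ordinary otherwise. W.o.p. $|S|=O(N/D^2)$ and there are $O(\Lambda^2)$ exceptional vertices.

Condition also on the labels of the neighbours of exceptional vertices. Call their cells, together with $j$, the *seeds*. Ordinary vertices share no neighbours with other vertices of $S$. The labels of their neighbours are still independent and uniform outside cell $i$.

Put $t=\lceil\Lambda^3\rceil$. If the bound fails, we can list $t$ ordinary vertices so that each has a neighbour close to a seed or to a neighbour of an earlier vertex. For each listed vertex there are at most $6t$ ways to specify such a relation. The relations form a forest, so they hold together with probability at most $(CD/N)^t$. The failure probability is at most
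$$\binom{|S|}{t}(6t)^t(CD/N)^t\le(C'/D)^t.\qquad∎$$

*Proof of Proposition 3.1.* Regard a labelling of $Q$ as a labelling of $Q^\circ$ in which twins are equal. Call the resulting law on labellings of $H_0\cup Q^\circ$ the *linked* law. The *unlinked* law uses independent labels conditioned on alignment. The cells have the same distribution under both laws.

Call a component of the comparison graph of $H_0\cup Q^\circ$ *pinned* if it touches its own cell. Call the cell assignment *good* if the conclusion of Lemma 3.3 holds and no pair of twins has both members in pinned components.

*Step 1: bad assignments are rare.* Fix cells for $H_0$ satisfying Lemma 3.3. Write $j\approx_ij'$ if $j,j'$ are close, or if some component for $H_0$ lying in cell $i$ touches both. For given $i,j$ there are $\lesssim1$ such $j'$.

Suppose both twins of $z\in Q$ are in pinned components, and let $i$ be their cell. Follow a path from either twin to a vertex that has a neighbour close to $i$. The portions of this path between vertices of $Q^\circ$ lie in single components for $H_0$. It follows that every neighbour of $z$ in $Q$ is connected to $z$ by a sequence of vertices of $Q$ whose consecutive cells are related by $\approx_i$.

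If $z$ is not in a 2-cycle, it has two distinct neighbours. Then there is a tree of such relations on three distinct vertices of $Q$, including $z$. Exposing the cell of $z$ first shows that this has probability $\lesssim M^{-2}$. If $z$ is in a 2-cycle, we get one relation and probability $\lesssim M^{-1}$.

*Step 2: comparison for a good assignment.* Let $F$ be the union of the unpinned components that meet $Q^\circ$. Then $|F|=O(\Lambda^3)$, and $F$ contains at least one member of each pair of twins. Call the position of a label within its cell its *offset*. Under both laws, the offsets outside $F$ are independent and uniform. Condition on them.

Given the cells, deciding whether a set is a tame chain only requires comparing two coordinates in the same cell whose companion coordinates are in close cells. Such a comparison involves two adjacent vertices of the comparison graph, or a loop and a vertex of a pinned component, or two loops. Hence activity is now a function of the order of the offsets in $F$. Twins are never compared, since one is an $x$-coordinate and the other a $y$-coordinate, so we break their ties by a fixed rule.

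Let $f$ be the number of vertices of $H_0$ in $F$. Each order has conditional probability at most $1/f!$ under the linked law, and exactly $1/|F|!$ under the unlinked law. The ratio is at most $|F|^{2r}\lesssim1$.

*Step 3.* Alignment has probability $M^{v-2r}$. By Lemma 3.2, the unlinked probability of activity is
$$\lesssim M^{2r-v}N^{\lfloor v/2\rfloor-2r}\lesssim N^{-\lceil v/2\rceil}.$$
Together with Steps 1 and 2, this proves the proposition. ∎

*Proof of Theorem 1.* Take $N^2=n'$; the theorem is trivial for bounded $N$. Let $z$ be a vertex of degree two in $H$ that is not in a loop or 2-cycle. Let $x,y$ be its two edges. Let $H'$ be obtained by splitting $z$ into two independently labelled vertices. We claim that for every 1-Lipschitz $f$,
$$|\mathbb Ef(\Phi(H))-\mathbb Ef(\Phi(H'))|\lesssim N^{-2}.\tag{3.1}$$

In either diagram let $S$ be the set of edges other than $x,y$, and put
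$$K=f(\Phi(S\cup\{x,y\}))-f(\Phi(S\cup\{x\}))-f(\Phi(S\cup\{y\}))+f(\Phi(S)).$$
The last three terms have the same expectations in $H$ and $H'$, and $K$ is bounded. So it suffices to show that $\mathbb P(K\ne0)\lesssim N^{-2}$ in each diagram.

If $K\ne0$, then $x,y\in W$. In the subgraph of edges lying in $W$, let $R$ be the union of the components containing $x$ and $y$. A given path of $200$ edges with distinct vertices lies in $W$ with probability $O(N^{-0.01})^{200}=O(N^{-2})$. We may therefore assume $|R|\le500$.

Let $H_0$ consist of the edges sharing no vertex with $R$. The edges in neither $R$ nor $H_0$ lie outside $W$, so they do not affect $\Phi$. Let $Q\subset R$ be the set of edges on which the function $T\mapsto\Phi(H_0\cup T)$, $T\subset R$, depends. Then $Q$ is active over $H_0$ and contains $x,y$. It has at least three vertices and no loop or 2-cycle. There are $O(1)$ possible pairs $(Q,R)$, so Proposition 3.1 gives (3.1).

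Starting from the cycle graph of $\sigma$, at most $N^2$ splits lead to the diagram $H_*$ with $a_1$ loops, $a_2$ two-cycles and $n'-2a_2$ isolated edges. By (3.1), Lemma 2.2 and Kantorovich–Rubinstein duality,
$$d_W\big(G(\sigma),G(H_*)\big)\lesssim1,\tag{3.2}$$
where $d_W$ is the Wasserstein-1 distance. Since $H_*$ depends only on $n,a_1,a_2$, the theorem follows. ∎

## 4. The reference model and Theorem 3

If a component $Q$ of $H$ is an isolated edge or a 2-cycle, then
$$\mathbb E\|G(H)-G(H\setminus Q)\|\lesssim N^{-1}.\tag{4.1}$$
Indeed, w.o.p. $\Phi(H)=G(H)\ge G(H\setminus Q)\ge\Phi(H\setminus Q)$. If the two ends differ, some nonempty subset of $Q$ is active, and Proposition 3.1 applies.

*Proof of Theorem 3(b).* Delete the 2-cycles of $H_*$. By (4.1), the expected change in $G$ is $o(N^{1/3})$. Deleting the loops changes $G_j^+$ by at most $a_1$ and $G_j^-$ by at most $j$. What remains is a uniform permutation of size $m=n'-2a_2$, with $\sqrt m=N+o(N^{1/3})$. Apply (3.2) and the Airy limit for uniform permutations. ∎

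From now on $N=\sqrt{n'}$ and $p=2a_2/n'$. Let $z^*$ denote the reflection of $z$ in the diagonal. Let $\omega_p$ be the union of two independent processes:

- a Poisson process of intensity $1-p$ in $[0,N]^2$;
- pairs $\{z,z^*\}$, where $z$ runs over a Poisson process of intensity $p$ above the diagonal.

On each side of the diagonal, $\omega_p$ is a Poisson process of intensity one. Let $\xi$ consist of $a_1$ independent uniform points of the diagonal.

Poissonizing $H_*$ adds or deletes $O(N)$ components in expectation. Except with exponentially small probability, all intermediate diagrams have $\Theta(N^2)$ non-loop edges. So (3.2) and (4.1) give
$$d_W\big(G(\sigma),G(\omega_p\cup\xi)\big)\lesssim1.\tag{4.2}$$

The next lemma is a Poisson analogue of Slepian's inequality.

**Lemma 4.1.** For any fixed finite set $\xi$, $\mathrm{LIS}(\omega_p\cup\xi)$ is stochastically nonincreasing in $p\in[0,1]$.

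*Proof.* Let $F(\omega)=\mathbf 1\{\mathrm{LIS}(\omega\cup\xi)\ge t\}$. Differentiating the Poisson weights gives
$$\frac{d}{dp}\mathbb EF(\omega_p)=\int\mathbb E\big[F(\omega_p\cup\{z,z^*\})-F(\omega_p\cup\{z\})-F(\omega_p\cup\{z^*\})+F(\omega_p)\big]\,dz,$$
integrated over the upper triangle. No increasing chain contains both $z$ and $z^*$. So the first value of $F$ is the maximum of the next two, and the integrand is nonpositive. ∎

Baik and Rains [BR] proved convergence of all moments of the rescaled $\mathrm{LIS}$ and $\mathrm{LDS}$ of fixed-point-free involutions. In Poissonized form this gives:

**(BR)** For a unit Poisson process in $\{0\le x\le y\le\ell\}$, with $\ell\ge1$, the longest increasing chain has length $2\ell+O(\ell^{1/3})$ and the longest decreasing chain has length $\ell+O(\ell^{1/3})$, in every $L^q$ with $q<\infty$.

*Proof of Theorem 3(a).* By Lemma 4.1, $\mathrm{LIS}(\omega_p)$ lies stochastically between $\mathrm{LIS}(\omega_1)$ and $\mathrm{LIS}(\omega_0)$. Both are $2N+O_{\mathbb P}(N^{1/3})$. The set $\xi$ adds at most $a_1$, and $0\le\sqrt n-N\le a_1$.

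Bound $\mathrm{LDS}(\omega_p)$ above by applying (BR) to the two triangles. Bound it below by applying [BDJ] to the two off-diagonal squares of side $N/2$. Here $\xi$ adds at most one. Conclude by (4.2). ∎

## 5. Facts about the directed landscape

The directed landscape [DOV] is a random continuous function $\mathcal L(x,s;y,t)$, defined for $s<t$. It is independent over disjoint time intervals and satisfies metric composition:
$$\mathcal L(x,s;y,t)=\max_z\,[\mathcal L(x,s;z,r)+\mathcal L(z,r;y,t)]\qquad(s<r<t).$$
Its law is invariant under translations, under reflections of space and time, and under scaling time, space and value by $r,r^{2/3},r^{1/3}$. The field $\mathcal K=\mathcal L+(x-y)^2/(t-s)$ is also invariant under shears. The law of $\mathcal L(0,0;0,1)$ is $F_2$.

For a continuous path $\pi$, put $\bar\pi(t)=(\pi(t),t)$. Its *length* $|\pi|$ is the infimum over partitions of $\sum\mathcal L(\bar\pi(t_{i-1});\bar\pi(t_i))$. A *geodesic* is a path whose length equals $\mathcal L$ at its endpoints. Geodesics exist for all endpoints and are a.s. unique for fixed endpoints.

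We use the following results.

**(F1)** [DV] Identify $(x,s)$ with the point $(sN+xN^{2/3},\,sN-xN^{2/3})$. For a unit Poisson process in the plane, give an increasing chain from $(x,s)$ to $(y,t)$ with $m$ points the *weight* $(m-2N(t-s))/N^{1/3}$. Let $d_N(x,s;y,t)$ be the maximal weight. Then $d_N\Rightarrow\mathcal L$, uniformly on compact subsets of $\{s<t\}$.

**(F2)** [DOV, Corollary 10.7] For all $u=(x,s;y,t)$,
$$|\mathcal K(u)|\le K(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)^{3/2}}{t-s}\Big)\log^{2/3}(\|u\|+2),$$
where $\mathbb P(K>m)\le Ce^{-cm^{3/2}}$.

**(F3)** The following hold a.s. Geodesics whose endpoints converge to a pair with distinct times have subsequential limits, and these are geodesics. If the limiting endpoints have a unique geodesic, the sequence eventually coincides with it on every interior compact time interval [DSV, Lemmas 3.1 and 3.3]. Every interior segment of a geodesic is the unique geodesic between its endpoints [Bh, Da].

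**(F4)** [DSV, Theorem 1.1] Let $\gamma$ be the geodesic from $(0,0)$ to $(0,1)$, and fix $t\in(0,1)$. Centre space at the maximizer of $\mathcal L(0,0;\cdot,t)+\mathcal L(\cdot,t+r;0,1)$, and rescale $[t,t+r]$ to $[0,1]$. This gives a directed landscape $\mathcal L_r$ and a geodesic $\gamma_r$ in it. As $r\to0$, $(\mathcal L_r,\gamma_r)\Rightarrow(\mathcal L,\Gamma)$. Here $\Gamma$ is the geodesic whose endpoints $x,y$ maximize
$$B(x)-R(x)+\mathcal L(x,0;y,1)-B(y)-R(y),$$
where $B$ is a two-sided Brownian motion, $R$ is a two-sided Bessel-3 process, and $B,R,\mathcal L$ are independent.

**(F5)** The landscape is a black noise [HP]. We use this in the following standard form [Ts]. Cut a bounded time interval into $2^m$ equal slabs, and independently resample each slab with a fixed positive probability. For any bounded function of the landscape on that interval, the covariance between its old and new values tends to $0$ as $m\to\infty$.

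We record four consequences. For $0<r\le1$, put
$$\psi(r)=r^{1/3}\log^{2/3}(e^2/r),\qquad w(r)=\sqrt{r\psi(r)}.$$
The constants $C$ below are random and finite, and depend on a bounded region containing the endpoints.

**(C1)** $|\mathcal K(x,s;y,t)|\le C\psi(t-s)$.

Indeed, the quadruples with $t-s\in[r,2r]$ are covered by $r^{-O(1)}$ scaled, translated and sheared copies of one compact set. Apply the tail bound in (F2) to each copy, and use Borel–Cantelli over dyadic $r$.

**(C2)** A geodesic of duration $r$ stays within $Cw(r)$ of its chord. Geodesics with duration bounded below satisfy $|\gamma(t+r)-\gamma(t)|\le Cw(r)$.

By (F2), these geodesics stay in a bounded region. A deviation $d$ from the chord costs at least $4d^2/r$ in the parabolic term, so (C1) gives the first claim. Repeated bisection gives the second.

**(C3)** For $s<s'<t'<t$ and any $b$, the geodesics from $[-b,b]\times\{s\}$ to $[-b,b]\times\{t\}$ have finitely many restrictions to $[s',t']$.

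Otherwise, a convergent sequence with distinct restrictions would contradict (F3), applied on a slightly larger interior interval.

**(C4)** For any path $\pi$ on $[s,t]$, the length of its restriction to $[s+\delta,t-\delta]$ tends to $|\pi|$ as $\delta\to0$.

One inequality follows from continuity of $\mathcal L$, applied to a fixed partition. The other holds because the two removed parts have length at most $C\psi(\delta)$ each.

## 6. Fixed points

Let $\Pi$ be a unit Poisson process in the plane. Let $\Xi$ be an independent Poisson process of points $(t,t)$, with intensity $N^{-\varepsilon}\,dt$, where $0<\varepsilon<1$. Let $L(s,t)$ and $L^+(s,t)$ be the lengths of the longest increasing chains of $\Pi$ and of $\Pi\cup\Xi$ in $[s,t]^2$. For an interval $I$, define the *gain*
$$g(I)=\sup_{s\le t\text{ in }I}\,[L^+(s,t)-L(s,t)].$$

**Proposition 6.1.** $\mathbb E\,g([0,N])=o(N^{1/3})$.

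The strategy, an induction on scales that controls visits of near-geodesics to the diagonal, is due to Sarkar, Sly and Zhang [SSZ] for exponential last passage percolation.

Let $Z(I)$ be the largest number of times $s_i\in I$, pairwise at distance at least $1$, such that the points $(0,s_i)$ lie on a common geodesic of $\mathcal L$. Write $Z_T=Z([0,T))$.

**Lemma 6.2.** For each $\eta>0$ there is an integer $b\ge2$ such that $\|Z_T\|_q\le C_{q,\eta}T^{1/3+\eta}$ for all $q\ge1$ and all powers $T$ of $b$.

*Proof.* The function $Z$ is subadditive, independent over disjoint intervals, and equal to one on half-open unit intervals. Let $m(T)$ be the least integer with $\mathbb P(Z_T\ge m(T))\le1/2$. Restarting at the successive integer times at which the count reaches $m(T)$ gives
$$\mathbb P(Z_T\ge j\,m(T))\le2^{-j}.$$
So it suffices to bound $m(T)$.

Cut $[0,bT)$ into $b$ equal blocks, and put $j=\lceil\log_24b\rceil$. With probability at least $3/4$, every block has $Z<j\,m(T)$.

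Rescale $[0,bT)$ to $[0,1)$. By translation invariance, we may replace the line $x=0$ by $x=a$, with $a$ independent and uniform in $[0,1]$. For a geodesic between two points of this line, discard the first two and the last two blocks that it meets. By (C3), its restrictions to the other blocks belong to a finite family of curves that depends on neither $a$ nor $T$.

By (C2), these curves are Hölder with exponent $2/3-\eta$. Averaged over $a$, the number of grid intervals of length $1/(bT)$ in which they hit $a$ is therefore $O(T^{1/3+\eta})$, with a random constant independent of $T$. So this number is at most $C_bT^{1/3+\eta}$ with probability at least $3/4$, for some deterministic $C_b$. Hence
$$m(bT)\le4\lceil\log_24b\rceil\,m(T)+C_bT^{1/3+\eta}+1.$$
Choose $b$ with $4\lceil\log_24b\rceil\le b^{1/3}/2$ and iterate. ∎

*Proof of Proposition 6.1.* Put $\eta=\varepsilon/10$ and $q=1/\eta$. Cut an interval $I$ into $T$ blocks of length $\ell$, with gains $g_1,\dots,g_T$. Let $Y$ be the largest $j$ for which there are $s_1<\dots<s_j$ in distinct blocks with
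$$\sum_i L(s_i,s_{i+1})\ge L(s_1,s_j)-\delta\ell^{1/3}.\tag{6.1}$$

Keeping every second point preserves (6.1) and separates the points by at least $\ell$. Let $\ell\to\infty$ in a coupling for (F1), and then let $\delta\to0$. By compactness, $Y$ is eventually at most $2Z_T+2$. Also $Y\le T$. So for each power $T$ of $b$ there is $\delta>0$ such that
$$\|Y\|_q\le CT^{1/3+\eta}$$
for all large $\ell$, with $C$ independent of $T$.

Take an optimal chain for $L^+(s,t)$, with $s,t\in I$. Call a block *used* if the chain has a point of $\Xi$ in it. In a used block $i$, replace the portion from the first to the last such point by an optimal $\Pi$-chain. This loses at most $g_i$ points. Hence $L^+(s,t)-L(s,t)$ is at most the sum of $g_i$ over used blocks.

Subchains of an optimal chain are optimal. So the first used points of $\Xi$ in any run of successive used blocks satisfy (6.1), provided that all those blocks have gain at most $\delta\ell^{1/3}/T$.

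Let $Y_{<i}$ and $Y_{>i}$ be defined like $Y$, using the blocks before and after $i$. Singling out the block with the largest gain, we obtain
$$g(I)^q\le\sum_{i=1}^Tg_i^q\Big[(1+Y_{<i}+Y_{>i})^q+T^q\,\mathbf 1\{\max_{j\ne i}g_j>\delta\ell^{1/3}/T\}\Big].$$
The bracket is independent of $g_i$. Fix $T$ large, and then $\delta$. Taking expectations gives, for large $\ell$,
$$\|g(I)\|_q\le T^{1/3+3\eta}\|g_1\|_q\quad\text{whenever}\quad\mathbb P(g_1>\delta\ell^{1/3}/T)\le T^{-q-1}.\tag{6.2}$$

At scale $\ell=N^\varepsilon$, the gain is at most a Poisson variable of mean one. Iterating (6.2) along $\ell=T^jN^\varepsilon\le TN$ gives
$$\|g([0,\ell])\|_q\le C(\ell/N^\varepsilon)^{1/3+3\eta}\le C'\ell^{1/3}N^{-\varepsilon/30}.$$
For large $N$, this bound and Markov's inequality verify the condition in (6.2) at the next step. ∎

## 7. Paths that cross a line finitely often

Ganguly, Ginsburg and Himwich [GGH] recently proved that the landscape is a two-dimensional black noise. In particular, it is determined by its restrictions to the two sides of a vertical line. We need an explicit variational form of this fact, which we prove directly.

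Let $\mathcal L^a(\mathbf p;\mathbf q)$ be the supremum of the lengths of paths from $\mathbf p$ to $\mathbf q$ that visit $x=a$ at finitely many times. Such suprema are universally measurable. Concatenation gives
$$\mathcal L^a(\mathbf p;\mathbf r)\ge\mathcal L^a(\mathbf p;\mathbf q)+\mathcal L^a(\mathbf q;\mathbf r).$$
Also $\mathcal L^a\le\mathcal L$, with equality when some geodesic avoids the line.

**Proposition 7.1.** Almost surely, $\mathcal L^0(0,0;0,1)=\mathcal L(0,0;0,1)$.

**Lemma 7.2.** The following hold almost surely.

1. For every $A$ and every bounded region there is $C$ such that, for all $a$ and $r\le1$, we have $\mathcal L^a(x,s;y,s+r)\ge-C\psi(r)$ whenever $|x-y|\le Aw(r)$.
2. For all $a$ and $s<t$, the function $\mathcal L^a(x,s;y,t)$ is continuous in $x,y\ne a$.

*Proof.* (1) By subdivision we may assume $r$ is small. If $a$ lies between $x$ and $y$, split the problem at $(a,s+r/2)$. By symmetry we may then assume $x,y\ge a$.

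Put $r_j=2^{-j}r$ for $j\ge2$. Join by geodesics, in time order, the points
$$(x+A'w(r_j),\,s+r_j)\quad\text{and}\quad(y+A'w(r_j),\,s+r-r_j).$$
For large $A'$, (C2) shows that the resulting path avoids the line except possibly at its ends. By (C1) and (C4), its length is at least $-C\sum_j\psi(r_j)\ge-C'\psi(r)$.

(2) By (1), nearly optimal paths $\pi$ have lengths locally bounded below. By (F2), they stay in a bounded region and satisfy $|\pi(s+\delta)-x|\le C\sqrt\delta$. Fix a small $\delta$. For $x'$ near $x$, a geodesic from $(x',s)$ to $\bar\pi(s+\delta)$ avoids the line, by (C2). Substituting it for the initial part of $\pi$ loses an amount that tends to zero uniformly as $|x'-x|\to0$. The other endpoint is handled in the same way. ∎

*Proof of Proposition 7.1.* We average over the position of the line. Put
$$c(\mathbf p;\mathbf q)=\int_{\mathbb R}(\mathcal L-\mathcal L^a)(\mathbf p;\mathbf q)\,da.$$
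The integrand vanishes outside the range of a geodesic. So $c$ is locally bounded, by Lemma 7.2(1). Under landscape scaling, $c$ scales like time.

For a geodesic $\pi$ on $[0,1]$ and an integer $J\ge2$, put $\mathbf p_i=\bar\pi(i/J)$ and
$$A_J(\pi)=\sum_{i=1}^Jc(\mathbf p_{i-1};\mathbf p_i)-c(\mathbf p_0;\mathbf p_J)=\int\Big[\mathcal L^a(\mathbf p_0;\mathbf p_J)-\sum_{i=1}^J\mathcal L^a(\mathbf p_{i-1};\mathbf p_i)\Big]da.$$
The last integrand is nonnegative. By Lemma 7.2(2) and Fatou's lemma, $A_J$ is lower semicontinuous on geodesics.

Let $\gamma$ be the geodesic from $(0,0)$ to $(0,1)$. For an interval $I$, let $c(I)$ be $c$ evaluated at the endpoints of $\gamma$ restricted to $I\cap[0,1]$. Define
$$S(r)=\frac1r\int_{-r}^1c([t,t+r])\,dt.$$

*Step 1: $S$ grows sublogarithmically.* By (C1), (C2) and Lemma 7.2(1), there is a finite random $K$ such that
$$c([t,t+r])\le Kw(r)\psi(r)=Kr\log(e^2/r).$$
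For fixed $t\in(0,1)$, (F4) and local boundedness show that $c([t,t+r])/r$ is tight as $r\to0$. Dominated convergence gives, for every constant $K_0$,
$$\mathbb E[S(r);\,K\le K_0]=o(\log(1/r)).\tag{7.1}$$

*Step 2: $A_J(\gamma)=0$ a.s.* Suppose not. By lower semicontinuity and (F3), there is $\delta>0$ for which the following event $\mathcal E$ has positive probability: every geodesic on $[0,1]$ with both endpoints in $(-\delta,\delta)$ has $A_J\ge\delta$.

In (F4), condition on $\mathcal L$ and $B$. By (F2) and the growth of Brownian increments,
$$B(x)-B(y)+\mathcal L(x,0;y,1)-\mathcal L(0,0;0,1)\le C(1+|x|+|y|)^{1/4}.$$
For any $A$, with positive probability $R(x)>A|x|^{1/4}$ for all $|x|\ge\delta$. For large $A$, this forces both endpoints of $\Gamma$ into $(-\delta,\delta)$. Hence
$$\kappa:=\mathbb P\big(\mathcal E,\ |\Gamma(0)|<\delta,\ |\Gamma(1)|<\delta\big)>0.$$

The law of $\mathcal L_r$ does not depend on $r$. Approximating $\mathbf 1_{\mathcal E}$ in $L^1$ by continuous functions, we get from (F4) that
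$$\liminf_{r\to0}\mathbb P(A_J(\gamma_r)\ge\delta)\ge\kappa\qquad\text{for each }t\in(0,1).$$
By scaling and subadditivity of $c$ along $\gamma$,
$$S(r/J)-S(r)\ge\int_0^{1-r}A_J(\gamma_r)\,dt,$$
where $\gamma_r$ is taken at time $t$ and $A_J$ is computed in $\mathcal L_r$.

Choose $K_0$ with $\mathbb P(K>K_0)<\kappa/2$. Fatou's lemma gives
$$\liminf_{r\to0}\mathbb E[S(r/J)-S(r);\,K\le K_0]\ge\delta\kappa/2.$$
Summing over $r=J^{-m}$ contradicts (7.1).

*Step 3: the loss is constant.* Let $\gamma^u$ be the geodesic from $(u,0)$ to $(u,1)$, and put $\Delta(u)=(\mathcal L-\mathcal L^0)(u,0;u,1)$. By Step 2, Fubini's theorem and translation invariance, there is a deterministic countable dense set of $u$ on which, a.s., for all $J$,
$$\Delta(u)=\sum_{i=1}^J(\mathcal L-\mathcal L^0)\big(\bar\gamma^u((i-1)/J);\,\bar\gamma^u(i/J)\big).$$

Restrict $u$ to a compact interval in $(0,\infty)$. For large $J$, (C2) shows that the first and last terms vanish for all such $u$. By (C3), the remaining sum takes only finitely many values. Since $\Delta$ is continuous, it is constant on $(0,\infty)$. As $u\to\infty$, the probability that $\gamma^u$ meets $x=0$ tends to zero. So $\Delta=0$ on $(0,\infty)$.

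Finally, scaling and Lemma 7.2(1) give, a.s. for all small dyadic $r$,
$$\mathcal L^0(0,0;0,1)\ge\mathcal L(w(r),r;w(r),1-r)-C\psi(r).$$
Let $r\to0$. ∎

## 8. Proof of Theorem 2

Under either hypothesis, $p\le\rho$ for some fixed $\rho<1$ and all large $n'$. By (4.2), it suffices to study $\omega_p\cup\xi$.

Two unit Poisson processes are *$p$-correlated* if they share a Poisson process of intensity $p$ and are otherwise independent. The part of $\omega_p$ above the diagonal and the reflection of the part below it are $p$-correlated. They can be extended to $p$-correlated processes on the whole plane.

**Lemma 8.1.** If $p\le\rho<1$, the functions $d_N$ of two $p$-correlated processes converge jointly to two independent landscapes.

*Proof.* Let $F$ be a bounded continuous function of finitely many values of $d_N$. The conditional expectation operator $T_p$ from one process to the other multiplies the $j$th Wiener–Itô chaos by $p^j$. It is positive semidefinite, so by Cauchy–Schwarz it suffices to show that $\mathrm{Cov}(F,T_pF)\to0$.

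Cut the relevant time interval into $2^m$ slabs, and let $F=\sum_SF_S$ be the Hoeffding decomposition over sets of slabs. The operator $T_p$ preserves this decomposition, and $F_S$ involves only chaoses of degree at least $|S|$. Therefore
$$\mathrm{Cov}(F,T_pF)\le\sum_{S\ne\emptyset}\rho^{|S|}\|F_S\|_2^2.$$
The right side is the covariance of $F$ before and after resampling each slab with probability $1-\rho$. By (F1) and metric composition, it converges as $N\to\infty$ to the same covariance for the landscape. By (F5), that tends to zero as $m\to\infty$. ∎

### Increasing subsequences

We have $N=\sqrt n+o(1)$ and $a_1=o(N^{1-\varepsilon})$. So $\xi$ can be coupled to lie inside $\Xi$ with probability tending to one. Lemma 4.1, Proposition 6.1 and [BDJ] then show that the rescaled $\mathrm{LIS}$ is asymptotically stochastically at most $F_2$.

For the lower bound, discard $\xi$ and use the coordinates of (F1). The process $\omega_p$ agrees with a unit Poisson process $\Pi_+$ on $x>0$ and with another, $\Pi_-$, on $x<0$. By Lemma 8.1, their limits $\mathcal L_+$ and $\mathcal L_-$ are independent.

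Let $V$ be the supremum of the lengths of paths from $(0,0)$ to $(0,1)$ with finitely many zeros, where positive excursions are measured in $\mathcal L_+$ and negative ones in $\mathcal L_-$. We show that $V$ stochastically dominates $F_2$, and that the rescaled $\mathrm{LIS}$ is asymptotically at least $V$.

*A preliminary bound.* Suppose $d_N\to\mathcal L$ almost surely. For points in a bounded region with $0\le t-s\le\delta$, we have, uniformly,
$$d_N(x,s;y,t)\le d_N(x,s-\delta;y,t)-d_N(x,s-\delta;x,s)\le-\frac{(x-y)^2}{2\delta}+C\psi(\delta)+o(1).\tag{8.1}$$
View discrete chains as polygonal curves. Then:

$(*)$ Let $\pi$ be a path of finite length that avoids $x=0$. For every sufficiently fine partition and all large $N$, the optimal chains between consecutive partition points avoid $x=0$.

Indeed, by (C1) the limiting weights of these chains are bounded below independently of the partition. By (8.1), a chain that reaches the line has weight at most $-c/\delta+C$, where $\delta$ is the mesh and $c>0$ depends on $\pi$.

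*The law of $V$.* Take two independent unit Poisson processes $\Pi,\widetilde\Pi$ and exchange their parts in $x<0$. This produces two independent processes, one agreeing with $\Pi$ on $x>0$ and the other on $x<0$. Take a joint subsequential limit $(\mathcal L,\mathcal L_+,\mathcal L_-)$ for $\Pi$ and these two processes.

By $(*)$, a path in $x>0$ has $\mathcal L_+$-length at least its $\mathcal L$-length, and likewise on the other side. By (C4), the same holds for excursions. In this coupling, Proposition 7.1 gives
$$V\ge\mathcal L^0(0,0;0,1)=\mathcal L(0,0;0,1).$$
So $V$ stochastically dominates $F_2$.

*Approximating $V$ by chains of $\omega_p$.* For a dyadic time interval of length $r\ge1/N$, consider the best weight of a chain between its endpoints on $x=0$ that stays on a prescribed side. By (BR), this weight has $L^{24}$ norm $O(r^{1/3})$.

Take a union bound over dyadic intervals, and decompose an arbitrary interval into dyadic ones. This gives a tight sequence $K_N$ such that, for all $0\le s\le t\le1$ and on either side, there is a chain from $(0,s)$ to $(0,t)$ of weight at least
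$$-K_N(t-s)^{1/4}-O(N^{-1/3}).\tag{8.2}$$
Pass to a subsequence and a coupling in which $K_N$ and both functions $d_N$ converge almost surely.

Let $\pi$ be a positive excursion on $[s,t]$ of finite $\mathcal L_+$-length. Take a partition whose first and last intervals have length $\delta$ and which is fine enough in between for $(*)$. Join the partition points by optimal $\Pi_+$-chains. Their total weight is at least $|\pi|-o(1)$, and only the first and last chains can meet $x=0$.

In the first chain, replace the portion up to its last visit to $x=0$ by a chain from (8.2). By (8.1) and (8.2), this loses at most $C\delta^{1/4}+o(1)$. Treat the last chain symmetrically. The resulting chain stays on the positive side, so it uses only points of $\omega_p$.

Negative excursions are handled in the same way. Concatenating finitely many excursions and letting $\delta\to0$ gives
$$\liminf_{N\to\infty}\frac{\mathrm{LIS}(\omega_p)-2N}{N^{1/3}}\ge V.$$
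This proves part (a).

### Decreasing subsequences

The set $\xi$ changes $\mathrm{LDS}$ by at most one, so we discard it. A decreasing chain crosses the diagonal once. Reflect the lower triangle onto the upper one, and then reverse the vertical axis. This gives
$$\frac{\mathrm{LDS}(\omega_p)-2N}{N^{1/3}}=\max_x\big[d_N^{(1)}(0,0;x,\tfrac12)+d_N^{(2)}(0,0;x,\tfrac12)\big],$$
where the two functions come from $p$-correlated processes.

We first localize the maximum. For $x\ge A$, all the relevant chains lie in the right triangle at the origin with legs $N+2AN^{2/3}$ and $N-2AN^{2/3}$. An area-preserving rescaling of the axes makes it isosceles, with legs at most $N-2A^2N^{1/3}$. By (BR) and symmetry,
$$\sup_{|x|\ge A}d_N^{(i)}(0,0;x,\tfrac12)\le-2A^2+O_{\mathbb P}(1),$$
uniformly in $A$. So the maximizer is tight.

By Lemma 8.1, the maximum converges in law to
$$\max_x\big[\mathcal L_+(0,0;x,\tfrac12)+\mathcal L_-(0,0;x,\tfrac12)\big]$$
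for independent landscapes $\mathcal L_\pm$. By time reversal and metric composition, this has the law of $\mathcal L(0,0;0,1)$, which is $F_2$. This proves part (b). ∎
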